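\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem{convention}[theorem]{Convention}

\newcommand{\NN}{\mathbb N}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Id}{Id}

\begin{document}

\title[Typical ITMs of infinite type]{Typical interval translation maps of
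infinite type are uniquely ergodic and weakly mixing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $m\ge2$ we construct a canonical probability measure on the space of
all interval translation maps of the circle with $m$ arcs. It is the limit
distribution of the integer maps whose discontinuities all lie on one cycle.
Almost every map for this measure is of infinite type, uniquely ergodic and
weakly mixing. The renormalization cocycle has simple Lyapunov spectrum, and the
dimension of the attractor is the ratio of the moduli of its extreme exponents.
\end{abstract}

\maketitle

\section{Introduction}

Let $m\ge2$. An \emph{$m$-fold rotation} is a map $T$ of a circle $\RR/L\ZZ$
given by
\[
 Tx=x+\tau_j \pmod L\qquad\text{for } x\in[c_j,c_{j+1}),
\]
where $0=c_1<\dots<c_{m+1}=L$. We call $c_1,\dots,c_m$ the \emph{cuts} and
$[c_j,c_{j+1})$ the \emph{arcs} of $T$. These are the \emph{interval translation
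maps} (ITMs) of the circle. The case $m=2$ is that of double rotations, and any
ITM on $m$ intervals becomes an $m$-fold rotation when the ends of its domain
are identified. Let $\Omega_n$ be the image of $T^n$. The \emph{attractor} of
$T$ is $\Omega=\bigcap_n\Omega_n$, and $T$ is of \emph{infinite type} if the
sequence $\Omega_n$ does not stabilize.

We put $\ell_j=c_{j+1}-c_j$, $t_j=Tc_j\in[0,L)$, $\tau_j=t_j-c_j$ and $|T|=L$,
and we regard $T$ as a point of the cone
\[
 \cP=\Big\{(\ell_1,\dots,\ell_m,t_1,\dots,t_m)\in\RR^{2m}:
 \ell_j\ge0,\ 0\le t_j\le\textstyle\sum_i\ell_i\Big\}.
\]
Let $\Delta=\{T\in\cP:|T|=1\}$.

Almost every irreducible interval exchange transformation (IET) is uniquely
ergodic \cite{Ma82,Ve82} and, unless it is a rotation, weakly mixing
\cite{AF07}. To ask the same about ITMs of infinite type one first needs a
measure carried by these maps. For IETs, Lebesgue measure can be recovered as
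the limit distribution of the integer maps with a single cycle, see \cite{DGZZ}.
We apply the same recipe to ITMs.

A map with integer parameters acts on the \emph{cells} $[i,i+1)$. We say that it
is \emph{cyclic} if the cells $[c_j-1,c_j)$ and $[c_j,c_j+1)$, $1\le j\le m$,
all belong to one periodic orbit. Let $\cS$ be the set of cyclic maps and let
$N(R)=\#\{T\in\cS:|T|\le R\}$. We prove

\begin{theorem}\label{thm:measure}
There are $\delta\in(0,2m)$ and $C>1$ such that
$C^{-1}R^\delta\le N(R)\le CR^\delta$ for all $R\ge m$. As $s\downarrow\delta$,
the measures
\[
 \mu_s=\Big(\sum_{T\in\cS}|T|^{-s}\Big)^{-1}
 \sum_{T\in\cS}|T|^{-s}\operatorname{Dirac}_{T/|T|}
\]
converge weakly to a probability measure $\mu$ on $\Delta$.
\end{theorem}

Our main result is the analogue for ITMs of the theorems of Masur, Veech and
Avila--Forni.

\begin{theorem}\label{thm:main}
For every $m\ge2$, $\mu$-almost every $m$-fold rotation is of infinite type,
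uniquely ergodic and weakly mixing. Its parameters are rationally independent,
and each of its orbits accumulates on every point of the attractor and on both
sides of every cut.
\end{theorem}

The renormalization which we use acts on the vector $(L,\tau_1,\dots,\tau_m)$ by
a cocycle with values in $\GL_{m+1}(\ZZ)$, see Section~\ref{sec:proofs}.

\begin{theorem}\label{thm:lyap}
This cocycle is log-integrable. Its Lyapunov exponents satisfy
$\theta_1>\theta_2>\dots>\theta_{m+1}$ and $\theta_2>0$. For $\mu$-almost every
$T$,
\[
 \dim_H\Omega=\dim_{\mathrm{box}}\Omega=\frac{\theta_1}{|\theta_{m+1}|}\in(0,1).
\]
\end{theorem}

Artigiani, Fougeron, Hubert and Skripchenko \cite{AFHS} proved typical unique
ergodicity for double rotations. They left open the case of general ITMs, and
they raised the questions of weak mixing and of the simplicity of the Lyapunov
spectrum. Theorems~\ref{thm:main} and~\ref{thm:lyap} answer these questions for
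the measure $\mu$. As far as we know, typical weak mixing was not known even for
double rotations.

The earlier works rely on a Rauzy-type induction designed for the family at
hand. We use instead the first return map to a small neighbourhood of the cuts.
This map can be replaced by any other with the same combinatorics, without
changing the way in which the circle is stacked over it. This gives a Markov
property. It also allows us to split a cyclic map of length $RR'$ into two cyclic
maps of lengths about $R$ and $R'$, so that $N(R)$ is essentially
submultiplicative. That inequality is the key step. It implies that the
renormalization is recurrent with finite mean return time, and so it plays the
role of the finiteness of the Masur--Veech volume.

\begin{remark}
The measure in \cite{AFHS} is defined through a particular induction, by
maximizing the entropy of a suspension flow. The definition of $\mu$ involves no
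choices. We expect the two to correspond when $m=2$, but we do not prove or use
this.
\end{remark}

\section{Historical remarks}

\subsection{Interval translation maps}
Boshernitzan and Kornfeld \cite{BK95} introduced ITMs, found the first map of
infinite type, and asked about invariant measures and spectral properties. They
conjectured that infinite type has zero Lebesgue measure. This was proved for
double rotations in \cite{BC12}, using the induction of \cite{SIA05}, and for
three intervals in \cite{Vo14}. Drach, Staresinic and van Strien \cite{DSS}
proved a topological version for any number of intervals. The present paper
concerns the dynamics inside the exceptional set.

\subsection{Results for special families}
Bruin and Troubetzkoy \cite{BT03} studied a two-parameter family of double
rotations, in which unique ergodicity can fail. Bruin \cite{Br07} extended it to
a family with $m+1$ branches and $m$ parameters. For comparison,
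$\dim\Delta=2m-1$. Bruin and Radinger \cite{BR} showed that weak mixing is
topologically generic among the Bruin--Troubetzkoy maps of infinite type.
Measures on these two families, for which almost every map is uniquely ergodic,
are due to Artigiani--Hubert--Skripchenko and to Chernyi--Skripchenko, see the
account in \cite{AAFHS}. The closest result to Theorem~\ref{thm:main} is that of
Artigiani, Avila, Ferenczi, Hubert and Skripchenko \cite{AAFHS}, who proved
typical weak mixing in the same two families. Typical rigidity in these families
is proved in \cite{HS}.

\subsection{Methods}
The construction of $\mu$ is that of Patterson and Sullivan \cite{Pa76,Su79}.
The set $U$ of Lemma~\ref{lem:nice} is built like the nice sets of
Rivera-Letelier \cite{RL07}. For weak mixing we use Veech's criterion
\cite{Ve84} and a version of the parameter exclusion of Avila and Forni
\cite{AF07}; we prove both in the form that we need. The idea of deducing
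$\theta_2>0$ from the fact that lengths shrink faster than return times grow
comes from \cite{BR,AAFHS}.

\section{The renormalization}

\begin{convention}
Intervals are closed on the left and open on the right, unless written
otherwise. ``Every orbit visits $J$'' means that it does so within a time
independent of the orbit. An interval \emph{moves rigidly} as long as its images
have no cut in their interior. Let $\Lambda(T)\subset\RR$ be the group generated
by the $2m$ parameters of $T$. We call $T$ \emph{generic} if $\Lambda(T)$ has
rank $2m$. A generic map has no periodic points, and no iterate of it sends a
cut to a cut. The constants $c,C$, and those implied by $\lesssim$ and $\asymp$,
depend only on $m$ and on auxiliary objects which are fixed once and for all.
\end{convention}

\subsection{Deformations}
Let $D_\eps=\bigcup_j[c_j-\eps,c_j+\eps)$.

\begin{lemma}\label{lem:entry}
If $T$ has no periodic points, then every orbit visits $D_\eps$.
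\end{lemma}

\begin{proof}
Otherwise, by compactness, some orbit stays at distance at least $\eps/2$ from
the cuts. It contains points $x$ and $T^nx=x+d$ with $0<|d|<\eps/4$. By
induction $T^{kn}x=x+kd$ for all $k$, so the orbit comes within $\eps/4$ of a
cut. This is a contradiction.
\end{proof}

Let $D$ be a finite union of intervals which contains a neighbourhood of each
cut and is visited by every orbit. Let $E$ be the first entry map to $D$, with
$E|_D=\Id$, and let $F=E\circ T|_D$ be the first return map. Let $\cI$ be a
finite partition of $D$ into intervals $I$ without cuts in their interior, on
each of which $F$ is a translation. Let $\cA$ be a finite partition of $D$ into
intervals, called \emph{letters}, such that every $I$ and every $F(I)$ is a union
of letters. A positive vector $\lambda\in\RR^{\cA}$ is \emph{balanced} if
$\sum_{A\subset I}\lambda_A=\sum_{A\subset F(I)}\lambda_A$ for all $I\in\cI$.

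\begin{lemma}\label{lem:deform}
The circle is partitioned into finitely many intervals, called \emph{tiles},
each of which is translated by $E$ onto a letter. Let $\lambda$ be balanced, and
let $\varphi$ be the piecewise affine map onto a new circle which gives length
$\lambda_A$ to every tile over $A$. Then there is an $m$-fold rotation
$T^\lambda$, with cuts $\varphi(c_j)$, which translates $\varphi(I)$ onto
$\varphi(TI)$ whenever $I$ belongs to $\cI$ or is a tile outside $D$. Its first
return map to $\varphi(D)$ translates $\varphi(I)$ onto $\varphi(FI)$ for
$I\in\cI$, and its parameters are integer linear forms in $\lambda$.
\end{lemma}

\begin{proof}
Suppose that $z$ enters $D$ at time $k\ge1$, in the interior of a letter $A$.
Slide $z$ in either direction. The points $z,\dots,T^kz$ slide with it at least
until some $T^iz$ with $i<k$ reaches an endpoint $p$ of $D$. Suppose that this
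happens while $T^kz$ is still interior to $A$, and take the largest such $i$.
If $I\in\cI$ has $p$ as an endpoint, then $T^kz$ is an endpoint of $F(I)$, which
is impossible. So the whole of $A$ pulls back along the orbit of $z$. This
defines the tiles, and shows that $T$ maps a tile outside $D$ onto a tile over
the same letter.

For $I\in\cI$, the map $E$ translates $T(I)$ onto $F(I)$. Hence $T(I)$ is a
union of tiles, one over each letter of $F(I)$. Since $\lambda$ is balanced,
$\varphi(I)$ and $\varphi(TI)$ have the same length, and $T^\lambda$ is well
defined. Consecutive pieces of an arc have consecutive images, so $T^\lambda$ is
a translation on each arc. It acts on the tiles outside $\varphi(D)$ as $T$ does,
which gives the return map. Each of its parameters is a sum of lengths of tiles.
\end{proof}

We call $T^\lambda$ a \emph{deformation} of $T$. Deforming it with the original
lengths gives back $T$.

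\begin{definition}
We write $T\sim_\eps T'$ if all arcs of $T$ and $T'$ are longer than $2\eps$ and
their first return maps to $D_\eps$ coincide, once the components of $D_\eps$
are identified by some bijection between the cuts.
\end{definition}

This relation is transitive, and it persists when $\eps$ is decreased.

\begin{lemma}\label{lem:lattice}
If $T\sim_\eps T'$ and neither map has periodic points, then
$\Lambda(T)=\Lambda(T')$.
\end{lemma}

\begin{proof}
Decrease $\eps$ so that it lies outside the rational span of
$\Lambda(T)+\Lambda(T')$. The common return map has letters with lengths in
$\Lambda(T')+\ZZ\eps$. By Lemmas~\ref{lem:entry} and~\ref{lem:deform},
$\Lambda(T)\subset\Lambda(T')+\ZZ\eps$. Hence $\Lambda(T)\subset\Lambda(T')$,
and we conclude by symmetry.
\end{proof}

\subsection{Explicit inverse branches}
Fix an index $j$ and integers $k=(k_1,\dots,k_m)$ with $4\le k_i\le k_j-5$ for
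$i\ne j$. Let $y$ be an $m$-fold rotation with translations $\tau_i$ and length
$d=|y|$. We define $T=W_{j,k}\,y$ by lengthening the $j$th arc until
$|T|=k_jd-\tau_j$, and by putting, modulo $|T|$,
\[
 Tx=\begin{cases}
 x+d&\text{on the $j$th arc},\\
 x+\tau_i-\tau_j+k_id&\text{on the $i$th arc, } i\neq j.
 \end{cases}
\]
Since $|\tau_i|\le d$, we have
\begin{equation}\label{eq:t}
 d\le t_j(T)\le2d,\qquad (k_i-3)d\le t_i(T)\le(k_i+3)d\quad(i\ne j).
\end{equation}

\begin{lemma}\label{lem:W}
The maps $W=W_{j,k}$ have the following properties.
\begin{enumerate}
\item[(a)] $W\in\GL_{2m}(\ZZ)$, $W\cP\subset\cP$ and $|Wy|\ge8|y|$. A product in
which every $j$ occurs maps $\cP\setminus\{0\}$ into the interior of $\cP$.
\item[(b)] $Wy\sim_\eps y$ if the arcs of $y$ are longer than $2\eps$, and
$W\cS\subset\cS$.
\item[(c)] Every orbit of $Wy$ visits the $j$th arc. If every orbit of $y$ visits
the $i$th arc within distance $r$ of a given end, the same holds for $Wy$.
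\item[(d)] Increasing $k_i$ by one adds $|y|$ to a single coordinate of $Wy$,
namely to $t_i$ if $i\ne j$ and to $\ell_j$ if $i=j$.
\end{enumerate}
\end{lemma}

\begin{proof}
The formulas are linear over $\ZZ$, and they can be inverted over $\ZZ$ starting
from $d=\tau_j(T)$. Together with \eqref{eq:t} they give (a) and (d).

Move the origin to $c_{j+1}$, so that the arcs other than the $j$th fill
$[0,d-\ell_j)$ both for $y$ and for $T$; here $\ell_j=\ell_j(y)$. The map $T$
sends these arcs into $[2d,|T|-d)$. After its first step, an orbit starting in
$J=[-\ell_j/2,d-\ell_j/2)$ advances by steps of $d$ until it has gone round the
circle and is back in $J$. Since $-|T|\equiv\tau_j\pmod d$, the first return map
to $J\cong\RR/d\ZZ$ is $y$. This gives (b). When the $y$-orbit arrives at
$x\in[d-\ell_j,d)$, the $T$-orbit passes through both $x-d$ and $x$. This gives
(c) for $i=j$, and the case $i\ne j$ is immediate.
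\end{proof}

We call $T$ \emph{recurrent} if every orbit visits $[c_j-\eps,c_j)$ and
$[c_j,c_j+\eps)$, for all $j$ and all $\eps>0$.

\begin{lemma}\label{lem:base}
There is a generic recurrent map $y_*\in\Delta$ which is not an eigenvector of
any non-scalar integer matrix, and there are products $X_n$ of the maps
$W_{j,k}$ such that the cones $X_n\cP$ decrease to the ray through $y_*$.
\end{lemma}

\begin{proof}
Let $X$ be a product in which every $j$ occurs. By the Perron--Frobenius theorem
the cones $X^q\cP$ shrink to a ray $\RR_+y_0$. By (d) the vectors $W_{j,k}y_0$
span $\RR^{2m}$. So, given $X_n$ and a proper subspace, we can choose
$X_{n+1}=X_nW_{j,k}X^q$ so that $X_{n+1}\cP$ is as thin as we like and meets the
subspace only at $0$. In this way we avoid, one after another, all rational
hyperplanes and all eigenspaces of non-scalar integer matrices.

For each $n$, the limit $y_*$ is the image of a map $y'=Xy''$ under at least $n$
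maps $W_{j,k}$. By (c), every orbit of $y'$ visits every arc. Hence every orbit
of $y_*$ visits each arc within $|y'|\le8^{-n}$ of each end.
\end{proof}

\subsection{The Markov property}
We fix $y_*$, and we fix $\eps_*<\min_j\ell_j(y_*)/2$, positive and rationally
independent of the parameters of $y_*$. Put $\eps(y)=\eps_*|y|$.

\begin{proposition}\label{prop:markov}
There is an open convex cone $V\ni y_*$ with the following property. Let $\cM$ be
the set of $M\in\GL_{2m}(\ZZ)$ such that $My\sim_{\eps(y)}y$ for all $y\in V$.
If $T$ and $y\in V$ are generic and $T\sim_{\eps(y)}y$, then $T=My$ for a unique
$M\in\cM$.
\end{proposition}

\begin{proof}
The combinatorics of the return map of $y$ to $D_\eps$ is decided by the signs of
finitely many integer linear forms in $(y,\eps)$. Those which vanish at
$(y_*,\eps_*)$ vanish identically. So on a conical neighbourhood of this point
the combinatorics is constant, and the lengths $\lambda(y,\eps)$ of the letters
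are integer linear forms. Choose $V$ so that $(y,\eps(y))$ lies in this
neighbourhood, and $2\eps(y)<\min_j\ell_j(y)$, for all $y\in V$.

Deforming $T$ with $\lambda(y',\eps')$ gives a map
$My'+\eps'b\sim_{\eps'}y'$, where the matrix $M$ and the vector $b$ are integral.
If $y'$ is generic, this map has no periodic points, so by
Lemma~\ref{lem:lattice} its parameters generate $\Lambda(y')$. This group is
countable and $\eps'$ ranges over an interval. Hence $b=0$, and then
$M\in\GL_{2m}(\ZZ)$. Finally $T=My$, and this determines $M$ since $y$ is generic.
\end{proof}

For $M\in\cM$ we have $MV\subset\cP$, so the coordinates of $My$ are
non-negative on $V$. Hence, uniformly in $M\in\cM$,
\begin{equation}\label{eq:dist}
 |My|\asymp\|M\|\,|y|\qquad\text{on any fixed closed subcone of } V\cup\{0\}.
\end{equation}

\subsection{Towers}
Let $\gamma(T)=(|T|,\tau_1,\dots,\tau_m)$, and let $\Gamma(T)$ be the group
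generated by its entries. If $T$ is generic, $\Gamma(T)$ is a direct summand of
$\Lambda(T)$ of rank $m+1$. Identify the circle with $[0,|T|)$ and put
$h^0=(0,1,\dots,1)$. For generic $T$, the displacement determines the time:
\begin{equation}\label{eq:time}
 T^nx-x=g\cdot\gamma(T)\ \text{ for a unique } g\in\ZZ^{m+1},
 \quad\text{and}\quad n=g\cdot h^0 .
\end{equation}

\begin{lemma}\label{lem:generate}
Let $T$ be generic and recurrent.
\begin{enumerate}
\item[(a)] An interval which meets every $\Omega_n$ is visited by every orbit.
\item[(b)] For every $J=[0,\eps)$, the points of the orbit of $0$ which lie in $J$
generate $\Gamma(T)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $I$ be the interval and let $\eps<|I|/2$. Take a very long orbit segment
which ends in $I$, say in its right half. Let $x$ be its last point in one of the
intervals $[c_j,c_j+\eps)$. Then $[c_j,x]$ meets no further cut to the right of
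its left end, since such a cut would produce a later point of this kind. So a
right neighbourhood of $c_j$ is carried into $I$, and every orbit visits this
neighbourhood. For the left half of $I$, use the intervals $[c_j-\eps,c_j)$.

(b) Let $\psi$ be the projection of $\Gamma(T)$ onto its quotient by the subgroup
in question. Let $E$ and $F$ be the first entry and first return maps of $J$.
The step function $u_0(x)=\psi(Ex-x)$ solves
\begin{equation}\label{eq:cob}
 u(x)-u(Tx)=\psi(Tx-x)
\end{equation}
outside $Y=\{x\in J:\psi(Fx-x)\ne0\}$. This set is a finite union of intervals
missed by the orbit of $0$. By (a), it is disjoint from some $\Omega_n$. So the
step function $u(x)=u_0(T^nx)+\psi(T^nx-x)$ solves \eqref{eq:cob} everywhere.

Extend $u$ to $\RR$ by $u(x+|T|)=u(x)-\psi(|T|)$. Its jumps define a finitely
supported function on the circle, which takes the same value at $x$ and $Tx$
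unless $x$ is a cut. If there is a nonzero jump, then there is one at a cut,
because there are no periodic points. By recurrence this cut lies in every
$\Omega_n$. So it has infinitely many preimages, none of them a cut, and $u$ jumps
at all of them. This is impossible. Thus $u$ is constant on $\RR$, and $\psi=0$.
\end{proof}

\begin{lemma}\label{lem:towers}
For each $M\in\cM$ there is $Q_M\in\GL_{m+1}(\ZZ)$ with
$\gamma(y)=Q_M\gamma(My)$ for all $y$. Moreover, there are an open cone
$V_0\ni y_*$, on which \eqref{eq:dist} holds, and generators $g_1,\dots,g_p$ of
$\ZZ^{m+1}$ with the following property. Let $y\in V_0$ be generic, $T=My$,
$D=D_{\eps(y)}$ and $h=Q_Mh^0$. Then there are intervals $J\subset J^+\subset D$
and an integer $H\asymp\|h\|$ such that
\begin{enumerate}
\item[(a)] $J^+$ moves rigidly for $H$ steps, and any orbit meets $J^+$ at most
$C$ times in $H$ consecutive steps;
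\item[(b)] $g_i\cdot h>0$ and $T^{g_i\cdot h}J\subset J^+$ for all $i$;
\item[(c)] every orbit of the return map to $D$ meets $J$, and both halves of
each component of $D$, within $C$ steps;
\item[(d)] $J$ is a union of at most $C$ intervals, each of which moves rigidly
and returns to $J$ within $CH$ steps.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider first the return map $F$ of $y_*$ to $D_{\eps_*}$. By
Lemma~\ref{lem:generate}(b), there is $n_0$ such that $F^{n_0}0\in[0,\eps_*)$ and
the points $F^i0\in[0,\eps_*)$ with $i\le n_0$ generate $\Gamma(y_*)$. Choose
$J^+=[0,\eps^+)$ so that each $F^iJ^+$, $i\le n_0$, lies in one element of $\cI$.
By the same lemma, finitely many returns $g_i\cdot\gamma(y_*)$ of $0$ to $J^+$
generate $\Gamma(y_*)$. Choose $J=[0,\eps^-)$ so short that it follows $0$
through these returns. Property (c) holds by recurrence.

We take $\eps^\pm$ rationally independent of each other and of the earlier data,
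and we scale them with $|y|$. As in Proposition~\ref{prop:markov}, these finitely
many combinatorial facts persist for $y$ in a cone $V_0\ni y_*$. They concern
only the return map, so they also hold for $T=My$.

The displacements of the returns just considered belong to $\Gamma(T)$, so
$\Gamma(y)\subset\Gamma(T)$. Both groups are direct summands of rank $m+1$ in
$\Lambda(y)=\Lambda(T)$, so they are equal. This gives $Q_M$. By \eqref{eq:time},
a displacement $g\cdot\gamma(y)$ takes $g\cdot h$ steps of $T$, which proves (b).
Also by \eqref{eq:time}, the return time is constant on each element of $\cI$, so
this element moves rigidly until it returns.

Let $H$ be the number of steps of $T$ in the $n_0$ steps of $F$ above. It is the
largest of the non-negative numbers $g\cdot h$, where $g$ runs over a fixed
generating set. Hence $H\asymp\|h\|$. During the $H$ steps which follow a visit
to $J^+$ there are only $n_0$ returns to $D$, which proves (a). By (c), the first
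returns to $J$ have finitely many itineraries under $F$, and their vectors $g$
lie in a fixed finite set. This proves (d).
\end{proof}

For a generic map, short intervals have long return times. So limits of
empirical measures give no mass to the cuts, and they are invariant. Let $\nu$ be
any invariant probability measure of the map $T$ in Lemma~\ref{lem:towers}. By
(a), (c) and (d),
\begin{equation}\label{eq:mass}
 \nu(J)\asymp\nu(D)\asymp1/H\asymp1/\|h\|.
\end{equation}
For $\psi\ge0$ we have
$\int_{J^+}\psi\circ T^i\,d\nu=\int1_{J^+}(T^{H-i}x)\,\psi(T^Hx)\,d\nu(x)$.
Therefore (a) and \eqref{eq:mass} give
\begin{equation}\label{eq:average}
 \frac1{H\nu(J)}\sum_{i<H}\int_{J^+}\psi\circ T^i\,d\nu\lesssim\int\psi\,d\nu .
\end{equation}
An interval $I$ of length at most $\eps(y)$ moves rigidly until it contains a
cut, which happens by Lemma~\ref{lem:entry}. At that time it lies in $D$. Hence
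\begin{equation}\label{eq:frostman}
 \nu(I)\le\nu(D)\lesssim1/\|h\|\qquad\text{if } |I|\le\eps(y).
\end{equation}
Covering the circle by such intervals, we obtain
\begin{equation}\label{eq:area}
 \|Q_Mh^0\|\lesssim\|M\|\qquad(M\in\cM).
\end{equation}

\section{Counting cyclic maps}

A cyclic map has only one periodic orbit of cells. Indeed, any other would avoid
the cells adjacent to the cuts, so its translate by $1$ would also be a periodic
orbit. Translating repeatedly, we reach the main orbit. But the main orbit
contains $[c_1,c_1+1)$, so the preceding translate contains $[c_1-1,c_1)$, a
contradiction.

\subsection{Submultiplicativity}

\begin{proposition}\label{prop:submult}
For all $R,R'\ge1$ we have $N(RR')\le C\,N(CR)\,N(CR')$.
\end{proposition}

\begin{proof}
Let $\eta=\lceil R'\rceil$ and $s=10\eta$, and let $T\in\cS$ with $|T|\le R\eta$.
We shall encode $T$ by two smaller cyclic maps. Let $\Sigma$ consist of the cuts
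and the points of $T^{-1}(0)$. It divides $[0,|T|)$ into at most $2m$ intervals,
on each of which $T$ is a translation into $[0,|T|)$. Put
$B=\bigcup_{\sigma\in\Sigma}[\sigma-s,\sigma+s)$.

\smallskip\noindent\emph{Step 1: almost periodic orbits outside $B$.}
For an itinerary $w$ of length $n$ with respect to these intervals, the points
which follow $w$ form an interval $Z_w$, on which $T^nx=x+d_w$. We call $w$
\emph{closing} if $|d_w|\le\eta$ and no nonempty proper prefix of $w$ has this
property. Distinct closing words have disjoint intervals $Z_w$. We call a closing
word \emph{free} if $x,\dots,T^{n-1}x\notin B$ for some $x\in Z_w$. In that case
$[x-s,x+s]\subset Z_w$, and the points within $s-\eta$ of $x$ follow $ww$.

All cyclic shifts of a free closing word are closing. Indeed, suppose that
$|T^{k+i}x-T^kx|\le\eta$ with $k<n$ and $0<i<n$. These two points travel together
for $n-k$ steps, so $|T^{n+i}x-T^nx|\le\eta$. This is impossible, since
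$T^nx\in Z_w$. The shifts are distinct, since a proper power is not closing.
Moreover $d_w\ne0$. Otherwise two adjacent cells of $Z_w$ would lie on the unique
periodic orbit, and one would reach the other in fewer than $n$ steps.

Choose $k<n$ minimizing the distance $r\ge s$ from $T^kx$ to the nearest point
$\sigma\in\Sigma$ on its left. For $i<n$, the point $T^{k+i}x$ is at distance at
least $r-\eta$ from $\Sigma$ on its left, and more than $s-\eta$ on its right. So
the $k$th shift of $w$ has an interval $Z=[a,z)$ with
$\sigma\le a\le\sigma+\eta<z$. We fix one such $Z$ for each cyclic class which
contains a free closing word. As $\sigma+\eta\in Z$, there are at most $2m$
classes.

If $z>\sigma+5s$, we call $[\sigma,z)$ a \emph{long section} and
$K=[\sigma+2s,z-s)$ its \emph{core}. Otherwise we round $z-\sigma$ down to a
multiple of $\eta$, and call the resulting interval $[\sigma,z)$ a \emph{short
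section}. Let $D$ be the union of $B$ and all sections, and let $E$ and $F$ be its
first entry and first return maps.

Consider a long section, with word of length $n$ and displacement $d$. If
$\sigma+2s\le x\le z-s$, then $x$ and $x+d$ lie in $Z$. So for $0<i<n$ the point
$T^ix$ lies in the interval of another shift of the word, and hence outside
$D\setminus B$. If $x\in K$, then $[x-s,x+s]\subset Z$, so $T^ix\notin B$ for
$0\le i<n$. On the other hand, the right end of some $T^iZ$, $i<n$, belongs to
$\Sigma$. We conclude:
\begin{enumerate}
\item[($*$)] $K$ is disjoint from $B$ and first returns to $D$ at time $n$,
translated by $d$. Its right endpoint $z-s$ reaches $B$ before time $n$, with no
intermediate return to $D$.
\end{enumerate}

\smallskip\noindent\emph{Step 2: two points of a fibre of $E$ are more than
$\eta$ apart.}
Suppose that $Ex=Ex'$ and $0<|x-x'|\le\eta$, and that the entry times are
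$k\le k'$. The two points travel together for $k$ steps, so $k<k'$. The point
$x''=T^kx'$ stays outside $D$ for $k'-k$ steps and then arrives at $T^kx$, within
$\eta$ of $x''$. So a prefix $w$ of its itinerary is a free closing word. In its
first $|w|$ steps, the orbit of $x''$ meets the interval of each shift of $w$, at
distance more than $s-\eta$ from the right end. It therefore meets a section,
which is a contradiction. In particular, each fibre has at most $R+1$ points.

\smallskip\noindent\emph{Step 3: types.}
The complement $D'$ of the cores in $D$ is a union of at most $C$ intervals, of
total length at most $C_0s$. We take $C_0\ge3$. Suppose that $F$ is discontinuous
at an interior point $x\notin\Sigma$ of $D'$. The images of the two cells adjacent
to $x$ travel together until exactly one of them enters $D$, and it does so at an
extreme cell of a component. By Step 2, there are at most $C$ such points $x$.

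Let $\cI$ be the partition of $D$ by $\Sigma$, the ends of the cores and the
discontinuities of $F$. Let $\cA$ be its refinement by the ends of the intervals
$F(I)$, the ends of $B$ and of the sections, and the points $\sigma+3s$ of the
long sections. There are at most $C$ letters. The \emph{type} of $(T,s)$ records
the order and adjacency of the letters, the roles of their endpoints, the letters
which make up each $I$ and each $F(I)$, and the lengths of the short sections
divided by $\eta$. It also records which letters are \emph{wide}, that is, longer
than $C_0s$. There are finitely many types. For each type that occurs we fix, once
and for all, a pair $(T^0,s^0)$ of that type. Let $\lambda$ and $\lambda^0$ be the
length vectors of $T$ and $T^0$.

A wide letter $A$ lies in $K\cap(K+d)$ for some core $K$. It lies outside
$[\sigma,\sigma+3s)$ and outside $F(I)$ for every $I\ne K$. So its length can be
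changed without affecting the balance equations or the value of $d$. Orbits cross
$A$ only by steps of $d$ inside $K$. Hence changing the length of $A$ by a
multiple of $d$ does not change the first return map to $B$, and so it preserves
cyclicity.

\smallskip\noindent\emph{Step 4: the fine map and the coarse map.}
For a wide letter $A$, let $e_A=|d|\lceil s/|d|\rceil\in[s,2s)$ and write
\[
 \lambda_A=\lambda^f_A+a_Ae_A,\qquad e_A\le\lambda^f_A<2e_A,\qquad
 a_A\in\ZZ_{\ge0}.
\]
Put $\lambda^c_A=\lambda^0_A+a_A|d^0|$, where $d^0$ is the displacement of the
corresponding core of $T^0$. For the other letters put $\lambda^f_A=\lambda_A$
and $\lambda^c_A=\lambda^0_A$. Let $T^f$ be the deformation of $T^0$ with
$\lambda^f$, and let $T^c$ be the deformation of $T$ with $\lambda^c$. By Step 3,
$T^f$ is cyclic because $T$ is, and $T^c$ is cyclic because $T^0$ is.

Since $T^0$ is fixed, $|T^f|\lesssim s$. Let $q_A\le R+1$ be the number of tiles of
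$T$ over $A$. Then
\[
 |T^c|=\sum_Aq_A\lambda_A^c\lesssim\sum_Aq_A+\frac1s\sum_Aq_A\lambda_A
 \lesssim R+\frac{|T|}s\lesssim R .
\]

\smallskip\noindent\emph{Step 5: the type, $T^c$ and $T^f$ determine $T$.}
Let $T'$ be $T^c$ or $T^f$, and let $\varphi$ be the map of
Lemma~\ref{lem:deform} which produces it. The set $\varphi(\Sigma)$ consists of the
cuts of $T'$ and the preimages of $0$. The letters which are not wide have the
same lengths in $T^c$ as in $T^0$, and the same lengths in $T^f$ as in $T$. So,
from the type and $s$, we know the images under $\varphi$ of $B$ and of the short
sections. For each long section we also know the interval
$\varphi[\sigma,\sigma+3s)$, the left end $x_0$ of $\varphi(K)$, and the length of
the part of the section which lies beyond the core.

Now we use ($*$). The number $n$ is the first return time of $x_0$ to
$\varphi[\sigma,\sigma+3s)$ under $T'$. The right end of $\varphi(K)$ is the first
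point to the right of $x_0$ whose orbit meets $\varphi(B)$ before time $n$. Thus
we recover $\varphi(D)$, the return map, the letters and their lengths.

Hence $T^c$ gives the numbers $a_A$, and $T^f$ gives $\lambda^f$ and the
displacements $d$. Together they give $\lambda$. Finally, $T$ is the deformation of
$T^c$ with $\lambda$.
\end{proof}

Let $\delta=\limsup\log N(R)/\log R\le2m$. Applying the maps $W_{j,k}$ to one
cyclic map shows that $\delta>0$. By Proposition~\ref{prop:submult}, the
nondecreasing function $f(R)=CN(C^2R)$ satisfies $f(R^k)\le f(R)^k$. Hence
$f(R)\ge R^\delta$, that is,
\begin{equation}\label{eq:lower}
 N(R)\gtrsim R^\delta\qquad(R\ge m).
\end{equation}

\subsection{From cyclic maps to inverse branches}

\begin{lemma}\label{lem:graft}
We have $N(R)\le C\,\#\{M\in\cM:\|M\|\le CR\}$.
\end{lemma}

\begin{proof}
Let $u\in\cS$. We enlarge its cells and give its periodic orbit a small drift, in
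such a way that a copy of $y_*$ appears near the cuts.

The periodic orbit of $u$ runs through the cells $[c_j,c_j+1)$ according to an
$m$-cycle $\pi_+$, and through the cells $[c_j-1,c_j)$ according to an $m$-cycle
$\pi_-$. By \eqref{eq:t} we can choose $y=W_{1,k}\,y_*$, and a labelling $c_j'$ of
its cuts, with the following properties. In the cyclic order of the cuts,
$c'_{\pi_-j}$ immediately precedes $c'_j$. In the cyclic order of the points
$t_j'=y(c_j')$, the point $t'_{\pi_+j}$ immediately precedes $t'_j$. The lengths
$v_j^-$ of $[c'_{\pi_-j},c'_j)$ and $v_j^+$ of $[t'_{\pi_+j},t'_j)$ exceed
$2\eps_*$. These choices depend only on $\pi_\pm$. We have
$\sum_jv^\pm_j=d$, where $d=|y|$.

Fix a periodic cell $z$. Put $\chi_j^\pm=1$ if the periodic orbit leaves $z$ on
its way from the cell on the $\pm$ side of $c_j$ to the cell on the $\pm$ side of
$c_{\pi_\pm j}$. Otherwise put $\chi_j^\pm=0$. Since $\sum_j\chi_j^\pm=1$, we can
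solve
\[
 v_j^+=b^+_{\pi_+j}-b_j^++d\chi_j^+,\qquad
 v_j^-=b^-_j-b^-_{\pi_-j}+d\chi_j^- ,
\]
with $b_j^\pm=0$ for the index $j$ such that $c_j'=0$. Then $|b_j^\pm|\le md$.
Choose $\omega\in[100md,101md]$ with $\omega\equiv-t_1(y)\pmod d$. Then
\begin{equation}\label{eq:twist}
 b_j^-\equiv c_j',\qquad-\omega-b_j^+\equiv t_j'\pmod d .
\end{equation}

Denote the cell $[i,i+1)$ by $i$. Put $a(c_j)=b_j^++b_j^-$ and, when $i$ is not a
cut,
\[
 a(i)=a(ui)+d\,(1_{i=z}-1_{i-1=z}).
\]
The orbit of $i$ reaches a cut without repeating a point. So $a$ is well defined
and $|a|\le(2m+1)d$. On a new circle place points $p_i$, one for each cell, with
$p_i-p_{i-1}=\omega+a(i)$. If $i=c_j$, place the $j$th cut at
$p_i-\omega/2-b_j^+=p_{i-1}+\omega/2+b_j^-$. The equation for $a$ says that
$p_i\mapsto p_{ui}+d\,1_{i=z}$ extends to an $m$-fold rotation $T$ with these
cuts. Clearly $|T|\lesssim|u|$.

A point at small signed distance $x\ge0$ from the $j$th cut next comes near a cut
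at distance $x+v_j^+$ from the cut $\pi_+j$. If $x<0$, it arrives instead at signed
distance $x+v_j^-$ from the cut $\pi_-j$. Every orbit eventually follows the points
$p_i$ of the periodic orbit, and its offset from them increases by $d$ at each
turn. So it eventually crosses a cut from left to right. If this is the cut
$k=\pi_-j$, the orbit lands at a distance $x\in[0,v_j^-)$ from it. We identify
such a point with the point $c_k'+x$ of the circle of $y$.

The offset of this point from the next $p_i$ is $x-\omega/2-b_k^+$. At the next
crossing, at distance $x'$ from a cut $k'$, the offset has grown to
$x'+\omega/2+b_{k'}^-$. By \eqref{eq:twist}, $c'_{k'}+x'\equiv t'_k+x\pmod d$.
Thus successive crossings form an orbit of $y$. Since $v^\pm_j>2\eps_*$, the only
visits to $D_{\eps_*}$ are the crossings with $x<\eps_*$, and the passages at
signed distance $x-v_j^-\ge-\eps_*$ from the $j$th cut just before a crossing.
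These correspond exactly to the visits of the $y$-orbit to $D_{\eps_*}$. Hence
$T\sim_{\eps_*}y\sim_{\eps_*}y_*$, and $T$ has no periodic points.

By Lemma~\ref{lem:lattice}, $T$ is generic. By Proposition~\ref{prop:markov} and
\eqref{eq:dist}, $T=My_*$ with $M\in\cM$ and $\|M\|\lesssim|u|$. The parameter
vector of $T$ is $\omega u+\xi$, where the entries of $\xi$ are integer
combinations of the $v_j^\pm$. Since $y$ is generic, $\omega$ is not in their
rational span. So $M$ and $\pi_\pm$ determine $u$.
\end{proof}

\section{The measure}

\subsection{A full shift}
We let matrices act projectively on $\Delta$, and we give $V\cap\Delta$ the Hilbert
metric of $V$.

\begin{lemma}\label{lem:nice}
There is an open cone $U$, with $y_*\in U\subset V_0$, such that
$\cL=\{M\in\cM:MU\subset U\}$ is a monoid with the following properties.
\begin{enumerate}
\item[(a)] Each $M\in\cL\setminus\{\Id\}$ contracts distances by the factor $1/5$,
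and $|My|\ge2|y|$ on $U$.
\item[(b)] If $M,M'\in\cM$ and $MU\cap M'U\ne\emptyset$, then $M'\in M\cL$ or
$M\in M'\cL$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $MV\cap M'V\neq\emptyset$, this open set contains a generic point $My=M'y'$. If,
say, $|y'|\le|y|$, then $y\sim_{\eps(y')}y'$. By Proposition~\ref{prop:markov},
\begin{equation}\label{eq:compare}
 M^{-1}M'\in\cM\quad\text{or}\quad M'^{-1}M\in\cM .
\end{equation}

Fix $X=X_n$ from Lemma~\ref{lem:base} such that $X\cP\setminus\{0\}$ lies in $V$ and
has very small diameter. Let $V_1\subset V_0$ be a thin cone around $y_*$, and
suppose that $M\in\cM\setminus\{\Id\}$ and $MV_1\cap V_1\ne\emptyset$. Since $y_*$
is not an eigenvector of $M$, we can force $\|M\|$ to be as large as we wish by
shrinking $V_1$. In particular $|My|\ge2|y|$ on $V_1$.

Take a generic $y\in V_1$ with $T=My\in V_1$. Then $X^{-1}T$ is projectively close
to the interior point $X^{-1}y_*$ of $\cP$, so its arcs have length at least
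$c|T|>2\eps(y)$. By Lemma~\ref{lem:W}(b), $X^{-1}T\sim_{\eps(y)}y$. Hence
$X^{-1}M\in\cM$ and $MV\subset X\cP$. By Birkhoff's theorem on the Hilbert metric,
$M$ contracts by $1/5$. For any $M'\in\cM$ we also have $M'My\sim_{\eps(y)}y$, so
that $M'M\in\cM$.

Let $O\subset O'\subset V_1$ be the balls of small radii $\rho$ and $2\rho$ around
$y_*$. We claim that a finite connected union of sets $MO$, $M\in\cM$, lies in
$M_0O'$, where $M_0$ minimizes $|My_*|$ among the matrices involved. We argue by
induction on the number of sets. After we remove $M_0O$ from the family, each
component of the remaining union meets $M_0O$ and lies in some $M_1O'$. By
\eqref{eq:compare}, the expansion proved above and the minimality of $M_0$, we have
$M_1=M_0M$ with $M\in\cM\setminus\{\Id\}$. The set $MO'$ meets $O$ and has diameter
at most $4\rho/5$. So it lies in $O'$, which proves the claim.

Let $U$ be the cone over the component of $\bigcup_{M\in\cM}MO$ which contains $O$.
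In a finite connected union containing $O$ we have $M_0O'\cap O\ne\emptyset$ and
$|M_0y_*|\le1$, so $M_0=\Id$. Hence $U\cap\Delta\subset O'$. If $M\in\cM$ and $MU$
meets $U$, then $MU$ is a connected union of sets $MM'O$ with $MM'\in\cM$, and so
$MU\subset U$. Together with \eqref{eq:compare} this proves (b).
\end{proof}

Let $\cG$ be the set of elements of $\cL\setminus\{\Id\}$ which are not products of
two such elements. By Lemma~\ref{lem:nice}, $\cG$ generates $\cL$ freely, and the
sets $MU$, $M\in\cG$, are disjoint. We identify $\cL$ with the set of finite words
in $\cG$. A sequence $\omega\in\cG^\NN$ determines the point $y(\omega)\in\Delta$
to which the sets $\omega_1\cdots\omega_nU$ shrink. By \eqref{eq:dist},
$\|MM'\|\asymp\|M\|\,\|M'\|$ on $\cL$.

Fix a product $W_*$ of the maps $W_{j,k}$ with $W_*(\cP\setminus\{0\})\subset U$.
By Lemma~\ref{lem:W}(b), all products of the $W_{j,k}$ belong to $\cM$, and
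$W_*\cM\subset\cL$. So \eqref{eq:lower} and Lemma~\ref{lem:graft} give, for large
$R$,
\begin{equation}\label{eq:div}
 \#\{M\in\cL:\|M\|\le R\}\gtrsim N(cR)\gtrsim R^\delta,\qquad
 \sum_{M\in\cL,\ \|M\|\le R}\|M\|^{-\delta}\gtrsim\log R .
\end{equation}

\subsection{Recurrence}
By \eqref{eq:lower}, the series $\sum_{\cS}|T|^{-s}$ diverges at $s=\delta$. Let
$\mu$ be any weak limit point of $\mu_s$ as $s\downarrow\delta$. If $M\in\cM$, and
$y\in V$ is integral with $\eps(y)\ge1$, then $y$ is cyclic if and only if $My$ is.
Moreover $W_*\cS\subset\cS$. Passing to the limit, we get
\begin{equation}\label{eq:conformal}
 \mu(MA)=\int_A|My|^{-\delta}\,d\mu(y)\quad(M\in\cM,\ A\subset V\cap\Delta),
\end{equation}
\begin{equation}\label{eq:sub}
 \mu(W_*A)\gtrsim\mu(A)\quad(A\subset\Delta).
\end{equation}
Thus $\mu(U)>0$ and $\mu(MU)\asymp\|M\|^{-\delta}$.

Let $U_0=U\setminus\bigcup_{M\in\cG}MU$. The sets $MU_0$, $M\in\cL$, are disjoint.
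By \eqref{eq:div} and \eqref{eq:conformal}, $\mu(U_0)=0$. Hence $\mu|_U$ is the
image of a measure on $\cG^\NN$ whose cylinders $[M]$ have mass
$\asymp\|M\|^{-\delta}$. The images of this measure under the iterates of the shift
$\sigma$ are uniformly comparable to it. Averaging them gives a $\sigma$-invariant
probability measure $\PP$, comparable to $\mu|_U$, with \emph{bounded distortion}:
\begin{equation}\label{eq:bd}
 \PP\big([M]\cap\sigma^{-n}A\big)\asymp\PP[M]\,\PP(A)\qquad(M\in\cG^n).
\end{equation}
By \eqref{eq:bd} and the martingale convergence theorem, $\PP$ is ergodic.

\begin{lemma}\label{lem:integrable}
The function $\log\|\omega_1\|$ is $\PP$-integrable.
\end{lemma}

\begin{proof}
Let $n_R(\omega)$ be the number of $n$ with $\|\omega_1\cdots\omega_n\|\le R$. By
Lemma~\ref{lem:nice}(a), $n_R\lesssim\log R$. If the integral were infinite, the
ergodic theorem and $\|MM'\|\gtrsim\|M\|\,\|M'\|$ would give $n_R=o(\log R)$ almost
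surely, and hence in mean. But $\int n_R\,d\PP\gtrsim\log R$ by \eqref{eq:div}.
\end{proof}

\begin{lemma}\label{lem:zeroone}
Let $E(\omega)$ be a measurable family of subspaces of a finite-dimensional space.
Suppose that there are invertible linear maps $\rho_M$ such that
$\xi\in E(M\omega)$ if and only if $\rho_M\xi\in E(\omega)$, for $M\in\cL$. If some
$\xi\ne0$ belongs to $E(\omega)$ with positive probability, then the vectors which
belong to $E(\omega)$ almost surely form a nonzero subspace, invariant under all
$\rho_M$.
\end{lemma}

\begin{proof}
By the martingale convergence theorem and \eqref{eq:bd}, there are unit vectors
$\xi_k$, proportional to vectors $\rho_M\xi$, with
$\PP(\xi_k\notin E(\omega))<2^{-k}$. Any limit point of $(\xi_k)$ belongs to
$E(\omega)$ almost surely. The invariance follows from \eqref{eq:bd}.
\end{proof}

\begin{lemma}\label{lem:typical}
For $\PP$-almost every $\omega$ the map $y(\omega)$ is generic. The measure $\mu$
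is carried by $\bigcup_{M\in\cM}MU$.
\end{lemma}

\begin{proof}
Let $E(\omega)$ be the space of linear forms vanishing at $y(\omega)$, and let
$E_0$ be the space of those which do so almost surely. It is invariant under $W_*$
and $W_*W_{j,k}$, and hence under $W_{j,k}$. So a form in $E_0$ vanishes on all the
vectors $W_{j,k}\,y(\omega)$, for almost every $\omega$. By Lemma~\ref{lem:W}(d),
$E_0=0$. By Lemma~\ref{lem:zeroone}, every hyperplane has measure zero, which
proves the first assertion.

By \eqref{eq:sub}, for $\mu$-almost every $T$ the map $W_*T$ is generic and equals
$\omega_1\cdots\omega_ny_n$ with $y_n\in U$ and $|y_n|\to0$. Then $T$ is generic,
and $T\sim_{\eps(y_n)}y_n$ for large $n$. We conclude by
Proposition~\ref{prop:markov}.
\end{proof}

\section{Proof of the main results}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:measure}]
The restrictions to $U$ of two limit points of $\mu_s$ are comparable. By
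\eqref{eq:conformal} their relative density is $\sigma$-invariant, so it is
constant. By \eqref{eq:conformal} and Lemma~\ref{lem:typical}, the two probability
measures are proportional on $\Delta$, and hence equal.

By Lemma~\ref{lem:nice}, the sets $MU$ with $M\in\cL$ and $R\le\|M\|\le2R$ cover
each point at most $C$ times. They have measure $\asymp R^{-\delta}$, so their
number is $\lesssim R^\delta$. With \eqref{eq:div} this gives
$N(R)\lesssim R^\delta$. The lower bound is \eqref{eq:lower}.

It remains to see that $\delta<2m$. There is a nonempty open set of maps $y$ whose
image misses a neighbourhood of a cut. If such a map is generic, then $W_*y$ lies
in only finitely many sets $MU$, by Lemma~\ref{lem:towers}(c). So $U_0$ has positive
Lebesgue measure. The disjoint sets $MU_0\cap\Delta$ have Lebesgue measure
$\asymp\|M\|^{-2m}$. Hence $\sum_\cL\|M\|^{-2m}<\infty$, and $\delta<2m$ by
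\eqref{eq:div}.
\end{proof}

From now on we consider $T=M_0\,y(\omega)$, where $M_0\in\cM$ is fixed and $\omega$
is $\PP$-typical. This is enough, by Lemma~\ref{lem:typical} and
\eqref{eq:conformal}. Write $T=M_0\omega_1\cdots\omega_ny_n$ with $y_n\in U$. The
\emph{renormalization cocycle} is
\[
 Q_n(\omega)=Q_{\omega_1\cdots\omega_n}=Q_{\omega_n}\cdots Q_{\omega_1}.
\]
Lemma~\ref{lem:towers} applies to $T$ and $y_n$ for every $n$, with the primitive
integer vector $h_n=Q_n(\omega)Q_{M_0}h^0$ in the place of $h$.

\subsection{Lyapunov exponents}
We use the following criterion of Avila and Viana \cite[Theorem~7.1]{AV07}. Consider
a countable full shift with an invariant measure satisfying \eqref{eq:bd}, and a
log-integrable cocycle in $\SL_d(\RR)$ which depends only on the first symbol. If the
monoid generated by its values is pinching and twisting, then its Lyapunov spectrum
is simple. A Zariski dense monoid has both properties. Pinching follows from
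\cite{GM89}, and twisting asks only for finitely many nonempty Zariski open
conditions.

\begin{proof}[Proof of Theorem~\ref{thm:lyap}]
The Zariski closure of $\{Q_M:M\in\cL\}$ is a group. It contains $Q_W$ for every
$W=W_{j,k}$, since $W_*$ and $W_*W$ belong to $\cL$. Let $W'$ be obtained from $W$ by
increasing $k_i$ by one. Then $\gamma(W'y)=\gamma(Wy)+|y|v_i$, and the vectors
$v_1,\dots,v_m$ form a basis of the kernel of the coordinate $\tau_j$. Since
$|y|=\tau_j(Wy)$, we get
\[
 Q_{W'}^{-1}Q_W=\Id+v_i\otimes\tau_j,\qquad
 Q_WQ_{W'}^{-1}=\Id+(Q_Wv_i)\otimes|\cdot| .
\]
So the Zariski closure contains all elementary matrices, and hence $\SL_{m+1}(\RR)$.

In particular, finitely many vectors $Q_{M'}h^0$ with $M'\in\cL$ span $\RR^{m+1}$.
Applying \eqref{eq:area} to the products $M'M$ gives the first estimate in
\begin{equation}\label{eq:norms}
 \|Q_M\|\lesssim\|M\|\asymp\|Q_M^{-1}\|\qquad(M\in\cL).
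\end{equation}
The second follows from $Q_M^{-1}\gamma(y)=\gamma(My)$ and \eqref{eq:dist}. By
Lemma~\ref{lem:integrable}, the cocycle is log-integrable. By the criterion above
its spectrum is simple; if the determinant $-1$ occurs, we first induce on the words
of determinant $1$. By \eqref{eq:norms}, $\frac1n\log|y_n|\to\theta_{m+1}<0$.

Next we show that $\theta_1<|\theta_{m+1}|$. The function
$\Phi(M)=\log(\|M\|/\|Q_M\|)$ on $\cL$ satisfies $\Phi\ge-C$ and
$\Phi(MM')\ge\Phi(M)+\Phi(M')-C$. Let $W=W_{1,k}$ with $k_1=K$ and $k_i=K-5$ for
$i\ne1$, and let $W'=W_{2,k'}$ be defined in the same way. The entries of $Q_W$ are
$O(K)$, but its row $\tau_2(y)=\tau_2(Wy)+5\tau_1(Wy)$ is bounded. The entries of
$Q_{W'}$ are bounded, except in the column $\tau_2$, where they are $O(K)$. Hence
$\|Q_{WW'}\|\lesssim K$, while $\|WW'\|\gtrsim K^2$. For large $K$, the word
$M_1=W_*WW'$ therefore has $\Phi(M_1)\ge4C$. A word containing $r$ disjoint copies of
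$M_1$ has $\Phi\ge(r-1)C$. These copies occur with positive frequency, so
$\theta_1<|\theta_{m+1}|$. The exponents add up to zero, and hence $\theta_2>0$.

Apply Lemma~\ref{lem:zeroone} to the spaces of vectors with exponent less than
$\theta_1$. By irreducibility, $\frac1n\log\|h_n\|\to\theta_1$ almost surely. A point
of $\Omega$ has arbitrarily long pasts, and these pass through $J$. By
Lemma~\ref{lem:towers}(d), $\Omega$ is thus covered by $C\|h_n\|$ intervals of length
$\eps(y_n)$. So its upper box dimension is at most $\theta_1/|\theta_{m+1}|$. An
invariant measure is carried by $\Omega$, so \eqref{eq:frostman} and the mass
distribution principle give the same lower bound for $\dim_H\Omega$.
\end{proof}

\subsection{Excluding eigenvalues}
The sets $D_{\eps(y_n)}$ are nested, so \eqref{eq:mass} gives
\begin{equation}\label{eq:monotone}
 \|h_{n'}\|\ge c_1\|h_n\|\qquad(n'\ge n)
\end{equation}
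for a constant $c_1>0$. We use Euclidean norms.

\begin{proposition}\label{prop:AF}
For almost every $\omega$, if $\alpha\in\RR$ and
$\operatorname{dist}(\alpha h_n,\ZZ^{m+1})\to0$, then $\alpha\in\ZZ$.
\end{proposition}

\begin{proof}
We choose three constants in turn.

By integrability and the ergodic theorem, there is $\beta\in(0,1/4)$ with the
following property. Almost surely, for large $n$, the sum of
$\log\|Q_{\omega_i}^{-1}\|$ over any set of at most $2\beta n$ indices $i\le n$ is at
most $\theta_2n/8$.

There are at most $C_1^n$ sequences of at most $n$ vectors $e_i\in\ZZ^{m+1}$ with
$\sum\log(1+\|e_i\|)\le n$, because $\sum_e(1+\|e\|)^{-m-2}<\infty$. Fix $p>0$ with
$2C_1p^\beta<1$. We claim that there is $q$ such that, for every nonzero
$\xi\in\bigwedge^2\RR^{m+1}$, the matrix $B=Q_q(\sigma^n\omega)$ satisfies
\begin{equation}\label{eq:good}
 \|(\textstyle\bigwedge^2B)\xi\|\ge e^{q\theta_2/2}\,\|B\|\,\|\xi\|
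\end{equation}
with probability at least $1-p$, conditionally on any $\omega_1,\dots,\omega_n$. Let
$E(\omega)\subset\bigwedge^2\RR^{m+1}$ be the space of vectors with exponent less than
$\theta_1+\theta_2$. By Lemma~\ref{lem:zeroone} and irreducibility,
$\PP(\xi\in E(\omega))=0$ for every $\xi\neq0$. By compactness,
$\PP(\operatorname{dist}(\xi,E(\omega))\le r)\to0$ as $r\to0$, uniformly over unit
vectors $\xi$. For fixed $r$, Oseledets' theorem says that the unit vectors at
distance more than $r$ from $E(\omega)$ grow uniformly with exponent
$\theta_1+\theta_2$. With \eqref{eq:bd} this proves the claim.

Put $B_i=Q_q(\sigma^{iq}\omega)$, and write $h_i$ for $h_{iq}$ in the rest of the
proof. Call $i$ \emph{large} if $\|B_i\|>K$. We choose $K\ge1$ so that almost surely,
for large $n$,
\begin{equation}\label{eq:large}
 \sum_{i<n,\ i\text{ large}}\log(2+\|B_i\|)\le\beta n .
\end{equation}
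In particular, at most $\beta n$ indices $i<n$ are large.

Fix $i_0$ and $z_{i_0}\in\ZZ^{m+1}$. Given integer vectors $e_i$, define
$z_{i+1}=B_iz_i+e_i$ for $i\ge i_0$. Call $i$ \emph{bad} if \eqref{eq:good} fails for
$B=B_i$ and $\xi=z_i\wedge h_i$. For a fixed sequence $(e_i)$, this vector $\xi$
depends only on the symbols which precede the $i$th block. So the probability that
at least $\beta n$ indices $i<n$ are bad is at most $2^np^{\beta n}$. By the
Borel--Cantelli lemma, the following holds almost surely, for all $i_0$ and
$z_{i_0}$. If $n$ is large and $\sum_{i_0\le i<n}\log(1+\|e_i\|)\le n$, then fewer than
$\beta n$ indices $i<n$ are bad.

Let $\omega$ have all these properties. Suppose that $\alpha h_i=z_i+v_i$, where
$\alpha\notin\ZZ$, $z_i\in\ZZ^{m+1}$ and $v_i\to0$. Let
\[
 r_i=\operatorname{dist}(z_i,\RR h_i)=\frac{\|z_i\wedge h_i\|}{\|h_i\|}\le\|v_i\|.
\]
If $r_i=0$, then $z_i\in\ZZ h_i$ and $\operatorname{dist}(\alpha,\ZZ)\le\|v_i\|$. So
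$r_i>0$ for large $i$. Fix $\kappa>0$ with $(K+1)\kappa<1$ and $(2+1/c_1)\kappa<1$, and
take $i_0$ such that $0<r_i\le\|v_i\|\le\kappa$ for $i\ge i_0$. The integer vector
$e_i=z_{i+1}-B_iz_i=B_iv_i-v_{i+1}$ vanishes unless $i$ is large, and
$\|e_i\|\le1+\|B_i\|$. By \eqref{eq:large}, the previous paragraph applies to this
sequence.

If $i$ is neither large nor bad, then $r_{i+1}\ge e^{q\theta_2/2}r_i$. In all cases
$r_{i+1}\ge r_i/\|B_i^{-1}\|$. This is clear if $e_i=0$. Otherwise, let
$v'=\alpha'h_{i+1}-z_{i+1}$ have norm $r_{i+1}$. Then
$|\alpha'-\alpha|\,\|h_{i+1}\|\le\kappa$, and by \eqref{eq:monotone}
\[
 \|B_i^{-1}v'\|=\|v_i+(\alpha'-\alpha)h_i-B_i^{-1}e_i\|
 \ge1-\kappa-\kappa/c_1\ge\kappa\ge r_i .
\]
Combining these estimates, we get for large $n$
\[
 \log r_n\ge\log r_{i_0}+(n-i_0-2\beta n)\frac{q\theta_2}2-\frac{nq\theta_2}8 .
\]
The right-hand side tends to $+\infty$, which contradicts $r_n\le\kappa$.
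\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The map $T$ is generic by Lemma~\ref{lem:typical} and recurrent by
Lemma~\ref{lem:towers}(c). By Lemma~\ref{lem:generate}(a), every orbit accumulates on
every point of $\Omega$. By Theorem~\ref{thm:lyap}, $\Omega$ contains no interval, so
$T$ is of infinite type. Let $J$, $J^+$ and $H$ be given by Lemma~\ref{lem:towers} for
$y_n$. As $n\to\infty$, we have $|J^+|\to0$ and $H\to\infty$.

We prove unique ergodicity. Let $f$ be continuous, and let $a_n$ be its average over
the first $H$ iterates of the left endpoint of $J$. Let $\nu$ be ergodic, and put
$\psi=|\frac1q\sum_{i<q}f\circ T^i-\int f\,d\nu|$. By \eqref{eq:average}, there is
$x\in J$ with $\frac1H\sum_{i<H}\psi(T^ix)\lesssim\int\psi\,d\nu$. Since $J$ moves
rigidly for $H$ steps,
\[
 \limsup_{n\to\infty}\Big|a_n-\int f\,d\nu\Big|\lesssim\int\psi\,d\nu .
\]
The right-hand side tends to $0$ as $q\to\infty$. Thus $\int f\,d\nu=\lim a_n$ does not
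depend on $\nu$.

Finally, suppose that $f\circ T=e^{2\pi i\alpha}f$, where $f$ is measurable and $|f|=1$.
Let $f_0$ be continuous and put $\psi=|f-f_0|$. Let $g$ be one of the generators in
Lemma~\ref{lem:towers}. For $x\in J$, the point $x'=T^{g\cdot h_n}x$ lies in $J^+$. So,
uniformly in $x\in J$ and $k<H$,
\[
 |e^{2\pi i\alpha\,g\cdot h_n}-1|=|f(T^kx')-f(T^kx)|
 \le\psi(T^kx)+\psi(T^kx')+o(1).
\]
We average over $x$ and $k$. By the invariance of $\nu$ and \eqref{eq:average}, the upper
limit of the left-hand side is $\lesssim\int\psi\,d\nu$, which can be made arbitrarily
small. The vectors $g$ generate $\ZZ^{m+1}$, so
$\operatorname{dist}(\alpha h_n,\ZZ^{m+1})\to0$. By Proposition~\ref{prop:AF},
$\alpha\in\ZZ$. Hence $T$ is weakly mixing.
\end{proof}

\section{Open questions}

\subsection{The support of $\mu$}
Is every generic recurrent map a projective limit of cyclic maps, and does it belong to
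the support of $\mu$? A positive answer would be a closing lemma for ITMs.

\subsection{Counting}
We do not know the value of $\delta$, or how $2m-\delta$ depends on $m$. One also expects
that $N(R)/R^\delta$ converges, and that $\log\|\omega_1\|$ has an exponential moment. The
latter would open the way to quantitative weak mixing.

\subsection{Geometrical interpretation}
The suspension of $(\cG^\NN,\sigma,\PP)$ with roof function
$\log|\omega_1y(\sigma\omega)|$ has a finite invariant measure, by
Lemma~\ref{lem:integrable}. It is a symbolic model for the analogue of the
Teichm\"uller flow sought in \cite{AFHS}. It would be interesting to realize it on a
moduli space of band complexes.

\end{document}
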